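\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ord}{ord}

\title{Explicit Khatri-Rao Measurements for One-Pass Tensor Train Recovery\\ Below the $r^{\log d}$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
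\maketitle

\begin{abstract}
We study the recovery of a $d$-mode tensor with side length $n$ and tensor train rank $r$ from a fixed, explicit list of rank-one (Khatri-Rao structured) linear measurements. Even to detect that such a tensor is nonzero, the smallest explicit lists previously known had about $dn\,r^{\log d}$ elements. We lower the exponent of $r$ to $O\big(\log d/\sqrt{\log\min\{d,\log r\}}\big)$. This is $O(\sqrt{\log d})$ when $d$ is polylogarithmic in $r$, and it is $o(\log d)$ whenever $d$ and $r$ both grow. We also give a deterministic one-pass algorithm that exactly recovers every tensor of rank at most $r$, with the same order of exponent and with linear dependence on $n$. In the language of algebraic complexity, we obtain hitting sets of size $s^{O(\log s/\sqrt{\log\log s})}$ for size-$s$ read-once oblivious algebraic branching programs with known variable order, in characteristic zero. To our knowledge this is the first improvement on the $s^{O(\log s)}$ bound of Forbes and Shpilka for this class. The main tool is a curve of small degree on which a product of two matrix polynomials can vanish only if its rank is much smaller than its inner dimension.
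\end{abstract}

\section{Introduction}

A tensor with many modes is usually too large to store. When it has low rank, one can instead keep a short list of linear measurements, update them as the entries stream by, and compute a factorization at the end. This saves memory only if the measurement operator is also compact. The simplest compact operators pair the data with rank-one tensors, and their matrices are Khatri-Rao products. If the tensor is available only as a multilinear form or a polynomial that can be evaluated, these are the only measurements one can take.

Such ensembles are normally drawn at random. Here we ask for one that is written down in advance and works for every low-rank tensor. We use the tensor train (TT) format, which has at most $dnr^2$ parameters. It includes all tensors of CP rank $r$ and all tensor rings of rank $\sqrt r$. Counting parameters shows that $O(dnr^2)$ generic rank-one measurements determine such a tensor, but it does not produce them. All known explicit constructions lose a factor of at least $r$ for each doubling of the number of modes. We show that this loss is not necessary.

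\subsection{Prior Work}

Sun et al.\ \cite{SGLTU} gave a one-pass algorithm for Tucker approximation. Hendrikx and De Lathauwer \cite{HD} gave conditions for exact recovery from Kronecker structured measurements. Haselby, Iwen, Needell, Rebrova and Swartworth \cite{HINRS} proved quasi-optimal error bounds for random Kronecker and Khatri-Rao structured leave-one-out measurements. Their guarantee holds with high probability for each fixed tensor, and their measurement count is exponential in $d$. They list coverage of further decompositions among the aims of such a framework. A randomized streaming algorithm for tensor trains is given in \cite{KVV}.

Forbes and Shpilka \cite{FS12} connected explicit rank-one measurements with black-box polynomial identity testing. Under this connection tensor trains become read-once oblivious algebraic branching programs (ROABPs), and a list of measurements that detects every nonzero tensor becomes a \emph{hitting set}. Finding small hitting sets for ROABPs is the algebraic counterpart of finding pseudorandom generators for small-space computation. Forbes and Shpilka \cite{FS13} achieved size $(ndr)^{O(\log d)}$, and Agrawal, Gurjar, Korwar and Saxena \cite{AGKS} matched this when the order of the variables is unknown. For known order and characteristic zero, Gurjar, Korwar and Saxena \cite{GKS} achieved $O(dn\,r^{\lceil\log d\rceil})$. Guo and Gurjar \cite{GG} improved the unknown-order bound when $r$ is much smaller than $d$. When $n=d=r=s$, all of these bounds are $s^{\Theta(\log s)}$.

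Better bounds are known for different problems. Polynomials with small ROABPs in \emph{every} variable order have hitting sets of size $(ndr)^{O(\log\log r)}$ \cite{GKS}, and polynomials of small Waring rank have hitting sets of polynomial size \cite{BLMSSS}. Recent work also gives explicit matrix substitutions of polynomial dimension for noncommutative formulas and branching programs \cite{OAI,BLMSSS,Lu}. These provide polynomially many linear measurements that determine a tensor train. Those measurements are not rank-one, however, and they do not give hitting sets for ROABPs.

\subsection{Contribution}

The constructions in \cite{FS13,GKS} follow the recursion of Impagliazzo, Nisan and Wigderson \cite{INW}. They merge neighbouring variables in pairs, and each of the $\log d$ levels costs a factor $r$ or more. We use a cheaper merge that costs roughly $K^{4}$, where $K$ is a small power of $r$. This merge can send a nonzero polynomial to zero. Our main lemma shows that, when it does, a certain matrix rank has dropped by a factor $K$. That rank lies between $1$ and $r$, so only $\log r/\log K$ failures can be nested inside one another.

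We then alternate between about $\sqrt{\log k}$ levels of cheap merges and one repair step of cost $r^{O(1)}$. This merges $k$ variables at total cost $r^{O(\sqrt{\log k})}$, in place of $r^{\log k}$. The balance between the two costs is similar to that in the theorem of Saks and Zhou \cite{SZ}. We have to enumerate the places where merges fail, so we take $k\le\log r$ and apply the result recursively.

The construction does not reach polynomial size. It concerns tensors of exactly low rank and exact arithmetic, and we prove no bound on its sensitivity to noise. We have not optimized constants, so the improvement over \cite{GKS} is asymptotic. Theorem~\ref{thm:main} states the result after the necessary notation.

\subsection{Tensor and Measurement Preliminaries}

Logarithms are to base $2$ unless marked otherwise, and $[m]=\{1,\dots,m\}$. Each mode of a tensor $\X\in\R^{n\times\dots\times n}$ is indexed by $0,\dots,n-1$. We write $X_{[j]}$ for the matrix whose columns are the mode-$j$ fibers of $\X$. The tensor $\X\times_j\Phi$ is obtained by applying the matrix $\Phi$ to each of those fibers. The outer product is denoted by $\otimes$.

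\begin{definition}[Tensor train rank]
The tensor $\X$ has TT rank at most $r$ if
\[
\X_{i_1,\dots,i_d}=G_1(i_1)G_2(i_2)\cdots G_d(i_d)
\]
for matrices $G_j(i)\in\R^{r_{j-1}\times r_j}$ with $r_0=r_d=1$ and all $r_j\le r$.
\end{definition}

Every nonzero tensor has a \emph{minimal} decomposition, in which $r_j$ is the rank of the matrix with rows $(i_1,\dots,i_j)$ and columns $(i_{j+1},\dots,i_d)$ \cite{Nis,Ose}. In a minimal decomposition the $r_j$ entries of $G_1(i_1)\cdots G_j(i_j)$ are linearly independent functions of the indices. The same holds for the entries of $G_{j+1}(i_{j+1})\cdots G_d(i_d)$.

Let $v_n(x)=(1,x,\dots,x^{n-1})^T$. We associate with $\X$ the polynomial
\[
f_\X(x_1,\dots,x_d)=\langle\X,\;v_n(x_1)\otimes\dots\otimes v_n(x_d)\rangle .
\]
Each value of $f_\X$ is a rank-one measurement of $\X$.

\begin{definition}[Width]
For a complex polynomial $F$ in two disjoint lists of variables $y$ and $z$, let $\rk_{y|z}F$ be the least $N$ such that $F=\sum_{\nu=1}^N g_\nu(y)h_\nu(z)$. The \emph{width} of $f\in\C[x_1,\dots,x_d]$ is the maximum of $\rk_{x_{\le j}|x_{>j}}f$ over $0\le j\le d$.
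\end{definition}

Equivalently, $\rk_{y|z}F$ is the rank of the coefficient matrix of $F$, indexed by monomials in $y$ and monomials in $z$. Hence $\X$ has TT rank at most $r$ exactly when $f_\X$ has width at most $r$.

\subsection{Khatri-Rao Structured Measurements and the Recovery Algorithm}

\begin{definition}[Generator]
A curve $\gamma=(\gamma_1,\dots,\gamma_d)\in\Q[y]^d$ is an \emph{$r$-generator} if $f(\gamma(y))\ne0$ for every nonzero $f\in\C[x_1,\dots,x_d]$ of width at most $r$, whatever its degree. We put $\deg\gamma=\max_j\deg\gamma_j$.
\end{definition}

Given an $r$-generator, let $\Omega_j$ be the Vandermonde matrix with rows $v_n(\gamma_j(a))^T$ for $a\in[dn\deg\gamma]$. Applying the row-wise Khatri-Rao product of $\Omega_1,\dots,\Omega_d$ to $\X$ gives the measurements
\begin{equation}\label{eq:kr}
f_\X(\gamma(a)),\qquad a\in[dn\deg\gamma].
\end{equation}
The polynomial $f_\X(\gamma(y))$ has degree less than $dn\deg\gamma$. So if $\X\neq0$ has TT rank at most $r$, these measurements do not all vanish.

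\subsubsection{Leave-One-Out Measurements}

For efficient recovery we use a two-sided form of leave-one-out measurements. Put
\[
w=r^2+1,\qquad T=(d+1)wn,\qquad m=dw\deg\gamma .
\]
For $t\in[T]$ let $\Phi_t\in\Z^{w\times n}$ have rows $v_n(2^it)^T$ for $0\le i<w$, and let $\X_t=\X\times_1\Phi_t\dots\times_d\Phi_t$. For $j\in[d]$ and $0\le i<w$, define $B_{t,j}(i)\in\R^{m\times m}$ by
\begin{equation}\label{eq:loo}
B_{t,j}(i)_{a,b}=\Big\langle\X_t,\;\bigotimes_{l<j}v_w(\gamma_l(a))\otimes e_i\otimes\bigotimes_{l>j}v_w(\gamma_l(b))\Big\rangle .
\end{equation}
Each entry is the inner product of $\X$ with a fixed rank-one tensor. All entries can therefore be accumulated in one pass over a stream of additive updates to $\X$.

\subsubsection{The One-Pass Recovery Algorithm}

Algorithm~\ref{alg} first finds the column space of each unfolding and then finds the cores. This is the order used in \cite{SGLTU,HINRS}. Its second stage is the exact-rank case of the two-sided formula in \cite{KVV}.

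\begin{algorithm}[ht]
\SetKwComment{Comment}{\# }{}
\SetKwInOut{Input}{input}\SetKwInOut{Output}{output}
\DontPrintSemicolon
\caption{Deterministic One-Pass Tensor Train Recovery}\label{alg}
\Input{the measurements $B_{t,j}(i)$ of \eqref{eq:loo}}
\Output{TT cores $\hat G_1,\dots,\hat G_d$ of $\X$}
\lIf{all measurements vanish}{return the zero tensor}
\Comment{Factor recovery}
$S_{t,j}\gets$ the span of the vectors $(B_{t,j}(i)_{a,b})_{0\le i<w}$ over $a,b\in[m]$\;
$T^*\gets$ the set of $t\in[T]$ that maximize $\sum_j\dim S_{t,j}$\;
$Y_j\gets$ a basis matrix of $\{u\in\R^n:\Phi_tu\in S_{t,j}\text{ for all }t\in T^*\}$\;
\Comment{Core recovery}
Fix $t\in T^*$, and put $I_0=J_d=\{1\}$ and $\hat Z_0=1$\;
\For{$j\in[d-1]$}{
$Z_j\gets$ the matrix with entries $\sum_i\gamma_j(a)^iB_{t,j}(i)_{a,b}$\;
$\hat Z_j=Z_j[I_j,J_j]\gets$ a nonsingular submatrix of largest size\;
}
\For{$j\in[d]$}{
$H_j(i)\gets\hat Z_{j-1}^{-1}\,B_{t,j}(i)[I_{j-1},J_j]$ for $0\le i<w$\;
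$\hat G_j(i')\gets\sum_i\big(Y_j(\Phi_tY_j)^\dagger\big)_{i',i}\,H_j(i)$ for $0\le i'<n$\;
}
\end{algorithm}

\begin{thm}[Summary of the main results]\label{thm:main}
Let $n\ge1$, $d\ge2$ and $r\ge16$, and put
\[
\kappa=\frac{\log d}{\sqrt{\log\min\{d,\log r\}}}.
\]
\begin{enumerate}
\item There is an $r$-generator $\gamma\in\Q[y]^d$ of degree $r^{O(\kappa)}$. It can be computed deterministically in $d^{O(1)}r^{O(\kappa)}$ bit operations. Hence the $dn\,r^{O(\kappa)}$ rank-one measurements \eqref{eq:kr} detect every nonzero tensor of TT rank at most $r$.
\item For every tensor $\X$ of TT rank at most $r$, Algorithm~\ref{alg} returns an exact TT decomposition of $\X$ of rank at most $r$. It uses $d^4n\,r^{O(\kappa)}$ fixed rank-one measurements, and its number of arithmetic operations is polynomial in the number of measurements.
\end{enumerate}
All implied constants are absolute.
\end{thm}

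\begin{proof}
Part 1 is Theorem~\ref{thm:generator}. Part 2 follows from it and Theorem~\ref{thm:recovery}.
\end{proof}

\begin{rmk}
If $d\le(\log r)^{O(1)}$, then $\kappa=O(\sqrt{\log d})$. In general $\kappa/\log d\to0$ as $\min\{d,r\}\to\infty$. Part 1 with $2r$ in place of $r$ shows that $dn\,r^{O(\kappa)}$ measurements already distinguish any two tensors of TT rank at most $r$.
\end{rmk}

An ROABP of width $r$ in the order $x_1,\dots,x_d$ is a scalar-valued product $M_1(x_1)\cdots M_d(x_d)$ of univariate polynomial matrices with at most $r$ rows and columns.

\begin{corollary}[Identity testing]
Over any field of characteristic zero, ROABPs in a known order whose width, number of variables and individual degrees are at most $s\ge16$ have a hitting set of size $s^{O(\log s/\sqrt{\log\log s})}$. The set can be computed deterministically within a time bound of the same form.
\end{corollary}

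\begin{proof}
The coefficients of the program generate a field that embeds in $\C$, and the polynomial it computes has width at most $s$. Take the generator of Theorem~\ref{thm:main} with $d=r=s$ and evaluate it at $s^2\deg\gamma+1$ integers.
\end{proof}

\section{Preliminaries}

We first introduce the quantity that measures progress and show how to lower degrees without increasing it. We then state two analytic facts needed for the cheap merge.

\subsection{Window Ranks}

\begin{definition}[Window rank]
Let $I$ be a nonempty interval in the ordered list of variables of $f$. Write $x_{<I}$ and $x_{>I}$ for the variables before and after it. The \emph{window rank} of $I$ is
\[
\rho_f(I)=\max_{a\in\C^I}\ \rk_{x_{<I}|x_{>I}}\big(f|_{x_I=a}\big).
\]
We abbreviate $\rho_f(\{i\})$ to $\rho_f(i)$.
\end{definition}

A \emph{block substitution} divides the variables into consecutive blocks and replaces the variables of each block by polynomials in new variables. Different blocks use disjoint lists of new variables, and these lists inherit the order of the blocks.

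\begin{lem}[Monotonicity]\label{lem:mono}\leavevmode
\begin{enumerate}
\item If $f\ne0$ has width at most $r$ and $I\subseteq J$, then $1\le\rho_f(J)\le\rho_f(I)\le r$.
\item A block substitution does not increase the rank across any cut between two blocks. Nor does it increase the window rank of any union of consecutive blocks.
\item Upper bounds on width and on window ranks pass to coefficientwise limits of polynomials of bounded degree.
\end{enumerate}
\end{lem}

\begin{proof}
An expression $\sum_{\nu\le N}g_\nu(y)h_\nu(z)$ keeps its form when we substitute separately for $y$ and for $z$. Assigning constants to some variables is a special case. This proves parts 1 and 2. Part 3 holds because matrices of rank at most $N$ form a closed set.
\end{proof}

\subsection{Degree Reduction}

Let $f\ne0$ have total degree $e$, and let $f_e$ be its homogeneous part of degree $e$. Define $f^\circ(u)$ to be the lowest nonzero homogeneous part of $f_e(\one+u)$, where $\one=(1,\dots,1)$. If $\mu=\deg f^\circ$, then
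\begin{equation}\label{eq:zoom}
f\big(t(\one+\epsilon u)\big)=t^e\big(\epsilon^\mu f^\circ(u)+O(\epsilon^{\mu+1})\big)+(\text{terms of degree less than $e$ in $t$}).
\end{equation}
The next lemma is a multivariate version of an argument in \cite[Section 3]{GKS}.

\begin{lem}[Degree reduction]\label{lem:zoom}
Suppose $f\ne0$ has width at most $r$. Then $f^\circ$ has width at most $r$ and degree less than $r^2$ in each variable. Moreover $\rho_{f^\circ}(I)\le\rho_f(I)$ for every interval $I$.
\end{lem}

\begin{proof}
We have $f_e(x)=\lim_{t\to\infty}t^{-e}f(tx)$ and $f^\circ(u)=\lim_{\epsilon\to0}\epsilon^{-\mu}f_e(\one+\epsilon u)$. By Lemma~\ref{lem:mono}, neither limit increases the width or any window rank.

Fix $i$. The cuts on the two sides of $x_i$ show that $f_e\in V\otimes\C[x_i]\otimes W$, for spaces $V\subset\C[x_{<i}]$ and $W\subset\C[x_{>i}]$ of dimension at most $r$. Write $f_e=\sum_{a\in A}x_i^ag_a$ with $0\ne g_a\in V\otimes W$. The $g_a$ are homogeneous of distinct degrees, so they are linearly independent. Hence $|A|\le r^2$.

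The matrix with entries $\binom aj$, for $a\in A$ and $0\le j<|A|$, is invertible, because column operations turn it into a Vandermonde matrix. The span of the polynomials $(1+u_i)^a$, $a\in A$, therefore has a basis of the form $\phi_j=u_i^j+O(u_i^{|A|})$ for $0\le j<|A|$. Write
\[
f_e(\one+u)=\sum_{j<|A|}\phi_j(u_i)h_j,
\]
where $h_j$ does not involve $u_i$. Let $\ord h_j$ be the least degree of a monomial of $h_j$, and consider the indices $j$ that minimize $j+\ord h_j$. Each contributes $u_i^j$ times the lowest homogeneous part of $h_j$. These contributions cannot cancel, and all other terms have higher degree. Their sum is $f^\circ$, which thus has degree less than $|A|$ in $u_i$.
\end{proof}

\subsection{Small-Bias Shifts and Balanced Inner Products}

The symbol $\E$ denotes a uniform average over a finite index set. The first fact is the cyclic case of the Alon--Roichman theorem \cite{AR}, in the derandomized form of \cite{WX}.

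\begin{lem}[Small-bias shifts]\label{lem:bias}
Let $P\ge2$ and $\delta\in(0,1)$. There is a list $c_1,\dots,c_M\in\Z_P$ with $M=O(\delta^{-2}\log P)$ such that
\[
\big|\E_y\exp(2\pi\sqrt{-1}\,\xi c_y/P)\big|\le\delta\qquad\text{for all }\xi\in\Z_P\setminus\{0\}.
\]
It can be found deterministically in time polynomial in $P$ and $1/\delta$.
\end{lem}

\begin{corollary}[Mixing]\label{cor:mix}
For such a list, and for orthogonal projectors $\Pi_i$ and $Q_j$ $(i,j\in\Z_P)$ on a Hilbert space of dimension at most $N$,
\[
\big|\E_{i,y}\tr(\Pi_iQ_{i+c_y})-\E_{i,j}\tr(\Pi_iQ_j)\big|\le\delta N .
\]
\end{corollary}

\begin{proof}
Expand both families in Fourier series on $\Z_P$. The difference equals
\[
\sum_{\xi\ne0}\Big(\E_y\exp(2\pi\sqrt{-1}\,\xi c_y/P)\Big)\tr\big(\hat\Pi(\xi)^*\hat Q(\xi)\big).
\]
By Cauchy--Schwarz and Parseval, its modulus is at most $\delta\,(\E_i\|\Pi_i\|_F^2)^{1/2}(\E_j\|Q_j\|_F^2)^{1/2}\le\delta N$.
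\end{proof}

The second fact says that any family of subspaces can be trimmed slightly and then spread out by a suitable inner product. It is a one-sided variant of Forster's theorem \cite{For} and of the finiteness criterion for Brascamp--Lieb inequalities \cite{BCCT}.

\begin{lem}[Balanced inner products]\label{lem:scale}
Let $U_i\subseteq\C^N$ be finitely many subspaces, and let $\alpha>0$. There are a subspace $V\subseteq\C^N$ and a Hermitian inner product on $V$ such that
\[
\E_i\big[\dim U_i-\dim(U_i\cap V)\big]\le\alpha N
\qquad\text{and}\qquad
\E_i\,\Pi_i\succeq\frac\alpha2\,\mathrm{Id}_V ,
\]
where $\Pi_i$ is the orthogonal projector of $V$ onto $U_i\cap V$.
\end{lem}

\begin{proof}
See Appendix~\ref{app}.
\end{proof}

\section{Proofs of the Main Results}

Section~\ref{sec:tie} constructs the cheap merge and bounds the rank when it fails. Section~\ref{sec:round} arranges such merges into a round, and Section~\ref{sec:few} shows that $O(\sqrt{\log k})$ rounds reduce $k$ variables to one. Section~\ref{sec:together} passes from $k$ to $d$ variables and verifies the recovery algorithm.

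\subsection{Bounding the Rank When a Merge Fails}\label{sec:tie}

To merge two variables we replace them by $p(u)$ and $q(u)$. We choose the plane curve $(p,q)$ to run very close to a few lines of slope one, whose offsets are the small-bias shifts. On a fine grid the curve then looks like an expander graph. As in the dimension expanders of \cite{LZ}, orthogonal projectors convert its spectral gap into a statement about dimensions.

\begin{thm}[A failed merge forces a rank drop]\label{thm:tie}
Let $K,r,\Delta\ge2$ be integers. There are polynomials $p,q\in\Q[u]$ of degree
\[
D\le C_0K^4\log(Kr\Delta),
\]
where $C_0\ge1$ is absolute, with the following property. Let $N\le r$. Let $A(t)$ be a complex polynomial matrix with $N$ rows and $B(t')$ one with $N$ columns, both of degree at most $\Delta$. If $B(q(u))A(p(u))=0$ identically, then
\[
\rank B(t')A(t)\le N/K\qquad\text{for all }t,t'\in\C .
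\]
The polynomials $p$ and $q$ can be computed deterministically in time polynomial in $Kr\Delta$.
\end{thm}

\begin{proof}
\emph{The curve.} Put $\delta=1/(24K^2)$ and $P=18r^3\Delta/\delta^2$. Take $c_1,\dots,c_M\in\{0,\dots,P-1\}$ from Lemma~\ref{lem:bias}, and let $D=2M$. Let $\sigma$ be the polynomial of degree less than $D$ with
\[
\sigma(2y-1)=c_y/P,\qquad\sigma(2y)=c_y/P-1\qquad(y\in[M]).
\]
From its coefficients compute an integer $\Lambda$ that bounds $|\sigma'|$ on $[0,D+1]$. Put $\eta=1/(4P(\Lambda+1))$ and
\[
p(u)=\frac2\eta\prod_{z=1}^D(u-z),\qquad q(u)=p(u)+\sigma(u).
\]
Fix $z\in[D]$. The values $p(z-\eta)$ and $p(z+\eta)$ have opposite signs and modulus at least $1$. So $p$ takes every value in $[0,1]$ on $[z-\eta,z+\eta]$. On the same interval $|\sigma(u)-\sigma(z)|<1/(4P)$.

Divide $[0,1)$ into cells $E_i=[i/P,(i+1)/P)$, indexed by $i\in\Z_P$. If $t$ lies in the middle half of $E_i$, then either $t+c_y/P$ or $t+c_y/P-1$ lies in the middle half of $E_{i+c_y}$. We conclude:
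\begin{equation}\label{eq:edges}
\begin{gathered}
\text{for every $t$ in the middle half of $E_i$ and every $y\in[M]$,}\\
\text{there is a real $u$ with $p(u)=t$ and $q(u)\in E_{i+c_y}$.}
\end{gathered}
\end{equation}

\emph{Projectors for $A$.} Suppose that $B(q(u))A(p(u))=0$, and that $\rank B(t_*')A(t)>N/K$ for some $t_*'$ and $t$. With $t_*'$ fixed, this inequality holds for all but finitely many $t$. For each $i$ choose $t_i$ in the middle half of $E_i$ for which it holds, and let $U_i$ be the column space of $A(t_i)$. Apply Lemma~\ref{lem:scale} with $\alpha=1/(2K)$ to obtain $V$, its inner product, and the projectors $\Pi_i$. For each $i$,
\[
\dim B(t'_*)V\ \ge\ \dim B(t'_*)U_i-\big(\dim U_i-\dim(U_i\cap V)\big).
\]
Averaging over $i$ shows that
\[
\varrho:=\max_{t'}\dim B(t')V>\frac NK-\alpha N=\frac N{2K}.
\]

\emph{Projectors for $B$.} Write the restriction of $B(t')$ to $V$ in an orthonormal basis of $V$. Choose $\varrho$ of its rows that are linearly independent for some $t'$, and call the resulting matrix $F(t')$. For real $t'$, the determinant of $FF^*$ is a nonzero real polynomial of degree at most $2N\Delta$. Away from its zeros,
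\[
Q(t')=F^*(FF^*)^{-1}F
\]
is an orthogonal projector of rank $\varrho$. It annihilates every vector of $V$ that $B(t')$ annihilates.

The real and imaginary parts of the entries of $Q$ are at most $2N^2$ rational functions. Each is bounded by $1$ and has numerator and denominator of degree at most $2N\Delta$. Each therefore has at most $4N\Delta$ intervals of monotonicity, and total variation at most $8N\Delta$. It follows that the oscillations of $Q$ on the cells, measured in operator norm, sum to at most $16N^3\Delta$.

Call a cell \emph{bad} if it contains a zero of $\det(FF^*)$, or if the oscillation of $Q$ on it exceeds $\delta$. The number of bad cells is at most
\[
2N\Delta+16N^3\Delta/\delta\le18r^3\Delta/\delta=\delta P .
\]
For each $j$, let $Q_j$ be the value of $Q$ at some point of $E_j$ where it is defined.

\emph{Comparing two averages.} Suppose that $j=i+c_y$ and that $E_j$ is not bad. By \eqref{eq:edges} there is $t'\in E_j$ with $B(t')A(t_i)=0$. Then $Q(t')\Pi_i=0$, and so $\tr(\Pi_iQ_j)\le\delta N$. For bad cells we use $\tr(\Pi_iQ_j)\le N$. Since $i+c_y$ is uniform on $\Z_P$,
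\[
\E_{i,y}\tr(\Pi_iQ_{i+c_y})\le2\delta N .
\]
On the other hand, $\E_i\Pi_i\succeq(\alpha/2)\mathrm{Id}_V$ gives
\[
\E_{i,j}\tr(\Pi_iQ_j)\ge\frac{\alpha\varrho}2>\frac N{8K^2}=3\delta N .
\]
These two bounds contradict Corollary~\ref{cor:mix}.
\end{proof}

\subsection{One Round of Merges}\label{sec:round}

In this subsection and the next, fix integers $r\ge16$ and $2\le k\le\log r$. Put
\[
\beta=\big\lceil\sqrt{\log k}\,\big\rceil,\qquad K=\big\lceil r^{1/\beta}\big\rceil,\qquad\Delta=r^{c},
\]
where $c$ is a large absolute integer. Let $p,q,D$ be given by Theorem~\ref{thm:tie}. We have $2^\beta\le r$, $K^\beta\le r^2$ and $(\log r)^\beta\le r^2$. Hence $D^\beta\le r^{10+\log(C_0(c+2))}$, and we can fix $c$ so that
\begin{equation}\label{eq:Delta}
kr^2D^\beta\le\Delta .
\end{equation}
Put $\Delta'=\Delta(\Delta+1)^5=r^{O(1)}$. Let $\mathcal P_\ell$ be the set of nonzero polynomials in $\C[x_1,\dots,x_\ell]$ that have width at most $r$ and degree less than $r^2$ in each variable.

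We merge the odd-numbered variables with one another, and separately the even-numbered variables. Two variables being merged are then always separated by a third that can be held fixed. Its window rank plays the role of $N$ in Theorem~\ref{thm:tie}.

\begin{lem}[One round]\label{lem:round}
Let $2\le\ell\le k$. There is a list $\Psi_\ell$ of at most $3^k$ block substitutions, computable in time $r^{O(1)}$. Each divides $[\ell]$ into consecutive groups $J_1,\dots,J_{\ell'}$ and uses one new variable $y_j$ for the group $J_j$. For every $f\in\mathcal P_\ell$, some $\psi\in\Psi_\ell$ has the following properties.
\begin{enumerate}
\item The polynomial $f\circ\psi$ is nonzero and has total degree at most $\Delta'$.
\item For each $j<\ell'$, either $|J_j|\ge2^\beta$, or $\rho_{f\circ\psi}(j)\le\rho_f(i)/K$ for some $i\in J_j$.
\end{enumerate}
\end{lem}

\begin{proof}
We describe a procedure that depends on $f$, and then count its possible outputs. It maintains a nonzero polynomial $F$ obtained from $f$ by a block substitution. We call the variables of $F$ \emph{seeds}.

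\emph{The procedure.} A \emph{segment} is a block that begins with an odd-numbered variable, ends with an even-numbered variable, and has two seeds. Its odd-numbered variables are polynomials in the first seed, and its even-numbered variables are polynomials in the second. Set aside $x_\ell$, and also $x_{\ell-1}$ if $\ell$ is even. The remaining variables form the initial segments $(x_1,x_2),(x_3,x_4),\dots$, each variable being its own seed.

Now perform $\beta$ steps. In each step, take every maximal run of adjacent segments and pair its segments from the left. The last segment of a run may be unpaired. Treat the pairs one at a time from left to right. For a pair $S,S'$ with seeds $(a_1,a_2)$ and $(b_1,b_2)$, there are three possible outcomes.
\begin{enumerate}
\item[(i)] The substitution $(a_1,b_1)=(p(u_1),q(u_1))$ would make $F$ zero. We do not make it, and we declare $S\cup S'$ \emph{frozen}, with four seeds.
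\item[(ii)] That substitution leaves $F$ nonzero, but the further substitution $(a_2,b_2)=(p(u_2),q(u_2))$ would make it zero. We make only the first, and declare $S\cup S'$ frozen, with three seeds.
\item[(iii)] The two substitutions together leave $F$ nonzero. We make both, and $S\cup S'$ becomes a segment with seeds $(u_1,u_2)$.
\end{enumerate}
Frozen blocks are not segments and take no further part in these steps. Every $x_i$ is always a polynomial of degree at most $D^\beta$ in one seed. By \eqref{eq:Delta}, the total degree of $F$ never exceeds $\Delta$.

\emph{Frozen blocks have small window rank.} Consider outcome (i). Let $x_i$ be the last variable of $S$, and put $N=\rho_f(i)\le r$. Assign arbitrary constants to $a_2$ and $b_2$. Then $x_i$ becomes a constant $\xi$, and
\[
f|_{x_i=\xi}=\sum_{\nu=1}^Ng_\nu(x_{<i})\,h_\nu(x_{>i}),
\]
where $g_\nu$ and $h_\nu$ may be taken to have degree less than $r^2$ in each variable. Let $z$ and $z'$ be the lists of seeds to the left and to the right of $S\cup S'$. After the substitutions made so far, $g_\nu$ depends only on $(z,a_1)$, and $h_\nu$ depends only on $(b_1,z')$. Both have degree at most $\Delta$.

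The coefficient matrix of $F$, with rows indexed by monomials in $z'$ and columns by monomials in $z$, therefore has the form $B(b_1)A(a_1)$ with inner dimension $N$. Outcome (i) says that $B(q(u_1))A(p(u_1))=0$. By Theorem~\ref{thm:tie}, this coefficient matrix has rank at most $N/K$ for all values of $a_1$ and $b_1$. The constants given to $a_2$ and $b_2$ were arbitrary, so
\begin{equation}\label{eq:drop}
\rho_F(S\cup S')\le\rho_f(i)/K .
\end{equation}

For outcome (ii), let $x_i$ be the first variable of $S'$, and assign a constant to $u_1$. This makes $x_i$ constant. The seed $a_2$ occurs only to its left, and $b_2$ only to its right. The same argument gives \eqref{eq:drop}. In both cases, each later substitution in the $\beta$ steps acts entirely on one side of the frozen block. By Lemma~\ref{lem:mono}, the bound \eqref{eq:drop} persists.

\emph{The groups.} After step $h$, every segment that is not last in its run consists of exactly $2^{h+1}$ of the variables $x_i$. This follows by induction. A segment can be short after a step only if it contains the last segment of a previous run, and then it is last in its new run.

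After step $\beta$, let each segment with $2^{\beta+1}$ variables be a group. Every other segment is immediately followed by a frozen block or by the variables set aside. Form one group from each frozen block, together with the short segment immediately before it if there is one. Form the last group in the same way from the variables set aside.

Each group $J_j$ has at most six seeds. Replace them by distinct members of the list
\[
y_j,\quad y_j^{\Delta+1},\quad\dots,\quad y_j^{(\Delta+1)^5},
\]
taken in order. This sends distinct monomials of $F$ to distinct monomials. Let $\psi$ be the complete substitution. Then property 1 holds. Every group except the last is either a full segment or contains a frozen block. Property 2 thus follows from \eqref{eq:drop} and Lemma~\ref{lem:mono}.

\emph{The list.} Each pair that is treated lowers the number of segments, so fewer than $k$ pairs are treated. The substitution $\psi$ depends on $f$ only through the sequence of outcomes. Let $\Psi_\ell$ consist of the substitutions arising from all such sequences. There are at most $3^k\le r^2$ of them. Each has degree and coefficient length $r^{O(1)}$ and can be computed in time $r^{O(1)}$.
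\end{proof}

\subsection{Bounding the Number of Rounds}\label{sec:few}

\begin{thm}[A hitting set in few variables]\label{thm:few}
There is a set $H\subset\Q^k$ with $|H|\le r^{O(\sqrt{\log k})}$ such that every $f\in\mathcal P_k$ is nonzero at some point of $H$. It can be computed deterministically in $r^{O(\sqrt{\log k})}$ bit operations.
\end{thm}

\begin{proof}
Put $f_0=f$. While $f_g$ has at least two variables, choose $\psi_g$ for it by Lemma~\ref{lem:round}, and put
\[
f_{g+1}=(f_g\circ\psi_g)^\circ .
\]
By Lemmas~\ref{lem:mono} and~\ref{lem:zoom}, we have $f_{g+1}\in\mathcal P_{\ell'}$, where $\ell'$ is the number of groups of $\psi_g$.

\emph{The process stops after at most $2\beta+1$ rounds.} Give each variable of $f_0$ length $1$. Give each variable of $f_{g+1}$ the sum of the lengths in its group. Define the \emph{grade} of variable $i$ of $f_g$ to be
\[
\frac{\log\len(i)}{\beta}+\frac{\log\big(r/\rho_{f_g}(i)\big)}{\log K}.
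\]
We have $1\le\len(i)\le k\le2^{\beta^2}$ and $1\le\rho_{f_g}(i)\le r\le K^\beta$. So every grade lies in $[0,2\beta]$.

We claim that every variable of $f_g$, except possibly the last, has grade at least $g$. This holds for $g=0$. Assume it for $g$, and let $j$ be a variable of $f_{g+1}$ other than the last. Its group $J_j$ does not contain the last variable of $f_g$, so every $i\in J_j$ has grade at least $g$. Lemmas~\ref{lem:mono} and~\ref{lem:zoom} give
\[
\len(j)\ge\len(i)\quad\text{and}\quad\rho_{f_{g+1}}(j)\le\rho_{f_g}(i)\qquad\text{for all }i\in J_j .
\]
If $|J_j|\ge2^\beta$, take $i\in J_j$ of least length, so that $\len(j)\ge2^\beta\len(i)$. Otherwise Lemmas~\ref{lem:round} and~\ref{lem:zoom} provide $i\in J_j$ with $\rho_{f_{g+1}}(j)\le\rho_{f_g}(i)/K$. In either case the grade of $j$ exceeds the grade of $i$ by at least one. This proves the claim. Since no grade exceeds $2\beta$, some $f_g$ with $g\le2\beta+1$ is univariate.

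\emph{Enumerating the choices.} Define sets $H_{\ell,g}\subset\Q^\ell$ as follows. Put $H_{1,g}=[r^2]$ for all $g$, and $H_{\ell,0}=\emptyset$ for $\ell\ge2$. For $\ell\ge2$ put
\[
H_{\ell,g+1}=\big\{\psi\big(t(\one+\epsilon u)\big):\ \psi\in\Psi_\ell,\ \ t,\epsilon\in[\Delta'+1],\ \ u\in H_{\ell'(\psi),g}\big\},
\]
where $\ell'(\psi)$ is the number of groups of $\psi$. These sets do not depend on $f$.

The final univariate polynomial is nonzero somewhere in $[r^2]$. Suppose that $f_{g+1}(u)\ne0$. By \eqref{eq:zoom}, the expression $(f_g\circ\psi_g)(t(\one+\epsilon u))$ is a nonzero polynomial in $(t,\epsilon)$, of degree at most $\Delta'$ in each. It is therefore nonzero for some $t,\epsilon\in[\Delta'+1]$. Working backwards through the rounds, we find that $f$ is nonzero at a point of $H=H_{k,2\beta+1}$. Moreover
\[
|H|\le r^2\big(3^k(\Delta'+1)^2\big)^{2\beta+1}=r^{O(\beta)} .
\]
Each round applies polynomials of degree and coefficient length $r^{O(1)}$, so it multiplies the bit length of a point by at most $r^{O(1)}$. This gives the time bound.
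\end{proof}

\subsection{Putting It All Together with Measurement Bounds}\label{sec:together}

We first remove the restriction on the degree.

\begin{lem}[From a hitting set to a generator]\label{lem:gen}
Suppose that every $f\in\mathcal P_k$ is nonzero at some point of the finite set $H\subset\Q^k$. Then there is an $r$-generator $\theta\in\Q[y]^k$ of degree at most $k^2r^4|H|$. It is computable in time polynomial in $k$, $r$ and the bit length of $H$.
\end{lem}

\begin{proof}
By Lagrange interpolation, take a curve $h\in\Q[z]^k$ of degree less than $|H|$ that passes through $H$. Put $L=kr^2$ and $b=L|H|$, and define
\[
\theta(y)=y^{Lb}\big(\one+y^{-b}h(1/y)\big).
\]
This is a polynomial curve of degree $Lb$, because $Lb-b\ge|H|$.

Let $f\ne0$ have width at most $r$ and total degree $e$. By Lemma~\ref{lem:zoom}, $f^\circ\in\mathcal P_k$, and so $\mu=\deg f^\circ<L$. Thus $f^\circ(h(z))$ is a nonzero polynomial of degree less than $b$. Apply \eqref{eq:zoom} with $t=z^{-Lb}$, $\epsilon=z^b$ and $u=h(z)$. Since $\mu+1\le L$, we obtain
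\[
z^{Lbe}f\big(\theta(1/z)\big)\equiv z^{\mu b}f^\circ(h(z))\pmod{z^{(\mu+1)b}} .
\]
The right side is not zero modulo $z^{(\mu+1)b}$. Hence $f(\theta(y))\neq0$.
\end{proof}

\begin{thm}[The generator]\label{thm:generator}
For $d\ge2$ and $r\ge16$ there is an $r$-generator $\gamma\in\Q[y]^d$ of degree $r^{O(\kappa)}$. It can be computed deterministically in $d^{O(1)}r^{O(\kappa)}$ bit operations.
\end{thm}

\begin{proof}
Let $k=\min\{d,\lfloor\log r\rfloor\}$. Theorem~\ref{thm:few} and Lemma~\ref{lem:gen} give an $r$-generator $\theta$ in $k$ variables whose degree and coefficient length are $r^{O(\sqrt{\log k})}$. Put $h=\lceil\log d/\log k\rceil$, and add unused variables so that there are $k^h$ in all.

Let $f\ne0$ have width at most $r$. Divide its variables into consecutive blocks of $k$. Replace the blocks one at a time by $\theta(y_1),\theta(y_2),\dots$. By Lemma~\ref{lem:mono} the width stays at most $r$. Each replacement also leaves the polynomial nonzero. Indeed, we can assign constants to all variables outside the block so that a nonzero polynomial remains. That polynomial has width at most $r$, so it is nonzero on $\theta$.

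We now have a nonzero polynomial of width at most $r$ in $k^{h-1}$ variables. Its degree has grown, but $\theta$ works for every degree. After $h$ repetitions one variable remains. Let $\gamma$ be the composite substitution, restricted to the original $d$ coordinates. Its degree and coefficient length are $r^{O(h\sqrt{\log k})}$. Since $k\le d$,
\[
h\sqrt{\log k}\le\frac{2\log d}{\sqrt{\log k}}=O(\kappa).\qedhere
\]
\end{proof}

It remains to verify the algorithm. The matrices $\Phi_t$ are the rank-preserving maps of \cite{FS12}, which refine those of \cite{GR}.

\begin{thm}[Exact one-pass recovery]\label{thm:recovery}
Let $\gamma$ be an $r$-generator, and let $\X$ have TT rank at most $r$. Then Algorithm~\ref{alg} returns a TT decomposition of $\X$ of rank at most $r$. It uses $O(d^4n\,r^8(\deg\gamma)^2)$ measurements, and a number of arithmetic operations polynomial in this quantity.
\end{thm}

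\begin{proof}
There are $Tdwm^2$ measurements, and the algorithm only performs linear algebra on matrices of polynomial size. This gives both counts. For correctness we may assume $\X\ne0$.

\emph{Most of the $\Phi_t$ preserve a given subspace.} Let $U\subseteq\R^n$ have dimension $e\le w$. Identify vectors with polynomials of degree less than $n$, and choose a basis $g_1,\dots,g_e$ of $U$ with distinct degrees $n_1,\dots,n_e$. Consider $\det[g_l(2^it)]$, with $l\in[e]$ and $0\le i<e$, as a polynomial in $t$. It has degree less than $wn$. Its leading coefficient is a nonzero multiple of the Vandermonde determinant $\det[2^{in_l}]\ne0$. So $\Phi_t$ fails to be injective on $U$ for fewer than $wn$ values of $t$.

Let $U_j$ be the column space of $X_{[j]}$. It is spanned by fibers of the $j$th core, so $\dim U_j\le r^2$. Call $t$ \emph{good} if $\Phi_t$ is injective on every $U_j$. More than $wn$ elements of $[T]$ are good, and $\X_t\ne0$ for each of them.

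\emph{The measurements factor.} Suppose that $\X_t\ne0$. Take a minimal decomposition of $\X_t$, with cores $G_j$ and ranks $r_j\le r$, and put $G_j[x]=\sum_ix^iG_j(i)$. Define $L_j\in\R^{m\times r_j}$ and $R_j\in\R^{r_j\times m}$ by
\[
\text{row $a$ of }L_j=G_1[\gamma_1(a)]\cdots G_j[\gamma_j(a)],\qquad
\text{column $b$ of }R_j=G_{j+1}[\gamma_{j+1}(b)]\cdots G_d[\gamma_d(b)].
\]
Empty products equal $1$. For a vector $z\ne0$, minimality shows that the polynomial $G_1[x_1]\cdots G_j[x_j]z$ is nonzero. It has width at most $r$, so its restriction to $\gamma$ is a nonzero polynomial of degree less than $m$. Hence $L_j$ has full column rank. In the same way $R_j$ has full row rank. By \eqref{eq:loo},
\[
B_{t,j}(i)=L_{j-1}G_j(i)R_j,\qquad Z_j=L_jR_j .
\]
It follows that $S_{t,j}$ is the span of the fibers of $G_j$. By minimality this is the column space of the mode-$j$ unfolding of $\X_t$. That description of $S_{t,j}$ also holds when $\X_t=0$.

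\emph{Factor recovery.} We always have $S_{t,j}\subseteq\Phi_tU_j$, with equality when $t$ is good. Therefore $\sum_j\dim S_{t,j}\le\sum_j\dim U_j$, with equality exactly for good $t$. So the measurements do not all vanish, and $T^*$ is the set of good values. If $u\notin U_j$, then $U_j+\R u$ has dimension at most $w$, and some good $t$ makes $\Phi_t$ injective on it. For this $t$ we have $\Phi_tu\notin S_{t,j}$. Thus the columns of $Y_j$ form a basis of $U_j$.

\emph{Core recovery.} Let $t$ be the good value chosen by the algorithm. The matrix $Z_j$ has rank $r_j$. Hence $\hat Z_j=\hat L_j\hat R_j$, where $\hat L_j=L_j[I_j,:]$ and $\hat R_j=R_j[:,J_j]$ are invertible. With $\hat R_0=\hat R_d=1$ we get
\[
H_j(i)=\hat R_{j-1}^{-1}G_j(i)\hat R_j ,
\]
so the $H_j$ are cores of $\X_t$. Finally, $Y_j(\Phi_tY_j)^\dagger\Phi_t$ is the identity on $U_j$. Applying $Y_j(\Phi_tY_j)^\dagger$ in mode $j$, for every $j$, therefore turns $\X_t$ back into $\X$.
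\end{proof}

\appendix
\section{Technical Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:scale}]
Choose $V$ to maximize $\E_i\dim(U_i\cap V)-\alpha\dim V$. This function takes only finitely many values, so a maximizer exists. Put $U_i'=U_i\cap V$. Comparing $V$ with $\C^N$ gives the first assertion. Comparing $V$ with its subspaces gives
\begin{equation}\label{eq:stable}
\E_i\big[\dim U_i'-\dim(U_i'\cap W)\big]\ge\alpha(\dim V-\dim W)\qquad\text{for all }W\subseteq V .
\end{equation}
If $V=0$ there is nothing more to prove. Otherwise identify $V$ with $\C^v$, and let the columns of $A_i$ be a basis of $U_i'$. For Hermitian matrices $G\succeq\mathrm{Id}$ define
\[
\varphi(G)=\E_i\ln\det(A_i^*GA_i)-\frac\alpha2\ln\det G ,
\]
where an empty determinant equals $1$.

We first show that $\varphi$ attains its minimum. Write $G=O^*\,\mathrm{diag}(\lambda_1,\dots,\lambda_v)\,O$ with $O$ unitary and $\lambda_1\ge\dots\ge\lambda_v\ge\lambda_{v+1}:=1$. By the Cauchy--Binet formula,
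\begin{equation}\label{eq:cb}
\det(A_i^*GA_i)=\sum_{|S|=\dim U_i'}\big|\det(OA_i)[S,:]\big|^2\prod_{j\in S}\lambda_j .
\end{equation}
Call a tuple of sets $S_i\subseteq[v]$ with $|S_i|=\dim U_i'$ \emph{admissible} if $\E_i|S_i\cap[j]|\ge\alpha j$ for all $j\in[v]$.

For a given $O$, let $S_i$ be the set of rows of $OA_i$ that are not in the span of the earlier rows. Then $|S_i\cap[j]|=\dim U_i'-\dim(U_i'\cap W_j)$, where $W_j$ is the common kernel of the first $j$ rows of $O$. By \eqref{eq:stable} this tuple is admissible, and all its minors are nonzero. Hence the function
\[
O\longmapsto\max_{(S_i)\text{ admissible}}\ \min_i\big|\det(OA_i)[S_i,:]\big|
\]
is positive. It is also continuous on the compact unitary group, so it is bounded below by some $\omega>0$. For every admissible tuple, summation by parts gives
\[
\E_i\sum_{j\in S_i}\ln\lambda_j=\sum_{j=1}^v\E_i|S_i\cap[j]|\,\ln\frac{\lambda_j}{\lambda_{j+1}}\ \ge\ \alpha\ln\det G .
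\]
Together with \eqref{eq:cb}, this yields $\varphi(G)\ge\frac\alpha2\ln\det G+2\ln\omega$. Since $G\succeq\mathrm{Id}$, the sublevel sets of $\varphi$ are compact. Let $G$ be a minimizer.

Give $V$ the inner product $\langle x,y\rangle=x^*Gy$, so that $\Pi_i=A_i(A_i^*GA_i)^{-1}A_i^*G$. Let $\langle z,z\rangle=1$ and $\epsilon\ge0$. Then $G_\epsilon=G+\epsilon Gzz^*G\succeq\mathrm{Id}$, and the matrix determinant lemma gives
\[
0\le\varphi(G_\epsilon)-\varphi(G)=\E_i\ln\big(1+\epsilon\langle z,\Pi_iz\rangle\big)-\frac\alpha2\ln(1+\epsilon).
\]
Dividing by $\epsilon$ and letting $\epsilon\to0$ shows that $\E_i\langle z,\Pi_iz\rangle\ge\alpha/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGKS} M. Agrawal, R. Gurjar, A. Korwar and N. Saxena. Hitting-sets for ROABP and sum of set-multilinear circuits. \emph{SIAM J. Comput.} 44(3), 669--697, 2015.

\bibitem{AR} N. Alon and Y. Roichman. Random Cayley graphs and expanders. \emph{Random Structures Algorithms} 5(2), 271--284, 1994.

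\bibitem{BCCT} J. Bennett, A. Carbery, M. Christ and T. Tao. The Brascamp--Lieb inequalities: finiteness, structure and extremals. \emph{Geom. Funct. Anal.} 17(5), 1343--1415, 2008.

\bibitem{BLMSSS} S. Bhardwaj, F. Lakhani, P. Mukhopadhyay, R. Saptharishi, P. Shastri and A. K. Sinhababu. Hitting sets from derivations: Waring rank and noncommutative ABPs. arXiv:2609.34436, 2026.

\bibitem{FS12} M. A. Forbes and A. Shpilka. On identity testing of tensors, low-rank recovery and compressed sensing. In \emph{Proc. STOC}, 163--172, 2012.

\bibitem{FS13} M. A. Forbes and A. Shpilka. Quasipolynomial-time identity testing of non-commutative and read-once oblivious algebraic branching programs. In \emph{Proc. FOCS}, 243--252, 2013.

\bibitem{For} J. Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. System Sci.} 65(4), 612--625, 2002.

\bibitem{GR} A. Gabizon and R. Raz. Deterministic extractors for affine sources over large fields. \emph{Combinatorica} 28(4), 415--440, 2008.

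\bibitem{GG} Z. Guo and R. Gurjar. Improved explicit hitting-sets for ROABPs. In \emph{Proc. APPROX/RANDOM}, 2020.

\bibitem{GKS} R. Gurjar, A. Korwar and N. Saxena. Identity testing for constant-width, and any-order, read-once oblivious arithmetic branching programs. \emph{Theory Comput.} 13(2), 1--21, 2017.

\bibitem{HINRS} C. Haselby, M. A. Iwen, D. Needell, E. Rebrova and W. Swartworth. Fast and low-memory compressive sensing algorithms for low Tucker-rank tensor approximation from streamed measurements. arXiv:2308.13709, 2023.

\bibitem{HD} S. Hendrikx and L. De Lathauwer. Block row Kronecker-structured linear systems with a low-rank tensor solution. \emph{Front. Appl. Math. Stat.} 8, 2022.

\bibitem{INW} R. Impagliazzo, N. Nisan and A. Wigderson. Pseudorandomness for network algorithms. In \emph{Proc. STOC}, 356--364, 1994.

\bibitem{KVV} D. Kressner, B. Vandereycken and R. Voorhaar. Streaming tensor train approximation. \emph{SIAM J. Sci. Comput.} 45(5), A2610--A2631, 2023.

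\bibitem{Lu} Z. Lu. Explicit matrix hitting points for noncommutative algebraic branching programs. arXiv:2610.37677, 2026.

\bibitem{LZ} A. Lubotzky and E. Zelmanov. Dimension expanders. \emph{J. Algebra} 319(2), 730--738, 2008.

\bibitem{Nis} N. Nisan. Lower bounds for non-commutative computation. In \emph{Proc. STOC}, 410--418, 1991.

\bibitem{OAI} OpenAI. One rational matrix hitting point for noncommutative formulas. Preprint, github.com/openai/math, 2026.

\bibitem{Ose} I. V. Oseledets. Tensor-train decomposition. \emph{SIAM J. Sci. Comput.} 33(5), 2295--2317, 2011.

\bibitem{SZ} M. Saks and S. Zhou. $\mathrm{BP_HSPACE}(S)\subseteq\mathrm{DSPACE}(S^{3/2})$. \emph{J. Comput. System Sci.} 58(2), 376--403, 1999.

\bibitem{SGLTU} Y. Sun, Y. Guo, C. Luo, J. Tropp and M. Udell. Low-rank Tucker approximation of a tensor from streaming data. \emph{SIAM J. Math. Data Sci.} 2(4), 1123--1150, 2020.

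\bibitem{WX} A. Wigderson and D. Xiao. Derandomizing the Ahlswede--Winter matrix-valued Chernoff bound using pessimistic estimators, and applications. \emph{Theory Comput.} 4, 53--76, 2008.

\end{thebibliography}
\end{document}
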